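\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\UU{\mathcal{U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[A Vogel--Fulcher law for bootstrap percolation]{Directed triangular bootstrap percolation obeys a Vogel--Fulcher law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to the value of an exponent, how the time taken by bootstrap percolation on the directed triangular lattice diverges at the critical probability. Let the initial density be $p_c+\eps$, and let $T$ be the infection time of the origin. We prove that, as $\eps\to0$, either $T$ remains bounded or $T=\exp(\eps^{-\Theta(1)})$, and that the second alternative has probability bounded away from zero. We also prove that the infected components have stretched exponential tails at $p_c$ itself.

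Balister, Bollob\'as, Przykucki and Smith introduced this model as the archetype of a subcritical $\UU$-bootstrap percolation model, and asked how $T$ depends on $p-p_c$. Singularities of this kind, which are characteristic of glasses, had been found in automata designed to have the same critical point as oriented percolation. No such identification is available for the directed triangular model.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bootstrap percolation close to the critical probability}

Let $\UU$ be a finite collection of finite non-empty subsets of $\ZZ^2\setminus\{0\}$. In \emph{$\UU$-bootstrap percolation} one begins with a set $A$ of infected sites, and at each step infects every site $v$ such that $v+X$ is already infected for some $X\in\UU$. The set of sites that are ever infected is the \emph{closure} $[A]$. Under the measure $\PP_p$, sites belong to $A$ independently with probability $p$. We write $T$ for the time at which the origin is infected, and set
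\[
\theta(p)=\PP_p(T=\infty),\qquad p_c=\inf\{p:\theta(p)=0\}.
\]

Bollob\'as, Smith and Uzzell \cite{BSU} sorted the families $\UU$ into three classes. For \emph{supercritical} and \emph{critical} families $p_c=0$, and they showed that as $p\to0$ the typical value of $T$ is $p^{-\Theta(1)}$ and $\exp(p^{-\Theta(1)})$ respectively. Balister, Bollob\'as, Przykucki and Smith \cite{BBPS} proved that $p_c>0$ for the remaining, \emph{subcritical}, families; this was extended to all dimensions in \cite{BBMS}. The first open problem in \cite{BBPS} (Question~10) asks for the missing counterpart of the estimates on $T$: how does $T$ behave in a subcritical model as $p\searrow p_c$?

\subsection{The directed triangular lattice}

The example put forward in \cite{BBPS} as archetypal is \emph{directed triangular bootstrap percolation} (DTBP). Here $v$ becomes infected when at least two of the sites
\begin{equation}\label{eq:nbrs}
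v+(-1,-1),\qquad v+(1,0),\qquad v+(0,1)
\end{equation}
are infected. By \cite[Corollary 3]{BBPS} we have $0<p_c<1/2$. For the rest of the paper, $T$, $\theta$ and $p_c$ refer to this model. Our main theorem answers the question for DTBP.

\begin{theorem}\label{thm:main}
There exist constants $c,C>0$ such that, as $\eps\searrow0$,
\[
\PP_{p_c+\eps}\big(T>\exp(\eps^{-c})\big)\to\theta(p_c)>0
\qquad\text{and}\qquad
\PP_{p_c+\eps}\big(T>\exp(\eps^{-C})\big)\to0 .
\]
\end{theorem}

The infection therefore proceeds in two stages. A proportion $1-\theta(p_c)$ of the sites is infected in bounded time. Almost nothing then happens until time $\exp(\eps^{-\Theta(1)})$, when the rest of the lattice is infected. In the physics of glasses, a time scale that is exponential in an inverse power of the distance to a non-trivial critical point is said to follow a (generalized) Vogel--Fulcher law. By monotonicity, Theorem~\ref{thm:main} can be put in the form used in \cite{BSU}.

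\begin{corollary}
If $0<\delta<\theta(p_c)$, then as $t\to\infty$,
\[
\inf\{p:\PP_p(T>t)\leq\delta\}=p_c+(\log t)^{-\Theta(1)}.
\]
\end{corollary}

Thus DTBP behaves like a critical family whose threshold has been moved from $0$ to $p_c$. The lower bound in Theorem~\ref{thm:main} comes from an estimate at the critical point. Connectivity here is that of the undirected triangular lattice.

\begin{theorem}\label{thm:tail}
There exists $c>0$ such that, for all large $n$,
\[
\PP_{p_c}\big(\text{the origin is in a component of $[A]$ of diameter at least $n$}\big)\leq\exp(-n^c).
\]
\end{theorem}

In particular the closure has no infinite component for $p\leq p_c$, which settles Questions~11 and~14 of \cite{BBPS} for this model.

\subsection{Earlier work}

Little was known about DTBP near $p_c$. The numerical bounds on $p_c$ were improved in \cite{Har21,HS}. Hartarsky \cite{Har21} showed, for every family, that there is a threshold above which $T$ has an exponential tail and below which it has infinite mean. He later identified this threshold with $p_c$ when all rules lie in a common half-plane \cite{Har22}, a condition that DTBP does not satisfy.

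The closest precedent for Theorem~\ref{thm:main} is the work of Toninelli, Biroli and Fisher \cite{TBF,TB} on jamming percolation, and in particular on the spiral model. They discovered that the anisotropy of critical oriented percolation can produce a discontinuous transition with a length scale diverging faster than any power. The mechanism behind our lower bound is theirs. The spiral model, however, is built so that its critical point is that of oriented percolation. It is \emph{symmetric} in the terminology of \cite{BBPS}, where it is stressed that the methods used for such models do not apply to typical ones.

We also use several other known ideas. Lemma~\ref{lem:AL} is in the style of Aizenman and Lebowitz \cite{AL}. Edge processes, and the block construction in Lemma~\ref{lem:thin}, are taken from Durrett \cite{Dur}. For independent oriented percolation, a polynomial bound on the width of critical paths was proved by Duminil-Copin, Tassion and Teixeira \cite{DTT}; Lemma~\ref{lem:thin} gives a bound of this kind in dependent environments, by a different argument. Lemma~\ref{lem:small} is modelled on the absence of directed paths in fractal percolation \cite{Cha,CPP}. Lemma~\ref{lem:response} combines Durrett's proof that the edge speed is strictly monotone \cite{Dur} with a comparison of pivotal probabilities in the manner of Aizenman and Grimmett \cite{AG}.

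\subsection{Organization of the paper}

Section~\ref{sec:outline} sketches the argument, and Section~\ref{sec:notation} introduces the objects that it uses. In Section~\ref{sec:oriented} we study directed paths in a general finitely dependent environment. We prove Theorem~\ref{thm:tail} in Section~\ref{sec:critical}, and in Section~\ref{sec:response} we quantify the effect of increasing $p$. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and Section~\ref{sec:open} lists some problems that we have not solved.

\section{Outline of the proof}\label{sec:outline}

We call a component of $[A]$ a \emph{hole}. A large hole stops growing in a given direction when it meets a healthy directed path of a certain kind, which we call a \emph{barrier}. Barriers have to avoid all the other holes, so they live in an environment with dependence on every scale. We truncate this dependence by taking account only of infections caused within distance $h$. If for some $h$ long barriers are exponentially rare, then a large hole can grow forever. Hence this does not happen at $p_c$.

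We draw two conclusions from this. First, holes of size comparable to the window of observation become rare as the window grows. Indeed, the steepest barriers are almost straight, so each scale at which such holes are common would reduce the greatest available slope by a fixed amount. Second, a barrier of length $n$ can be found in a strip of height $h^{c}n^{1-c}$. A growing hole therefore meets polynomially many independent chances of being stopped. A renormalization turns these two facts into Theorem~\ref{thm:tail}. Events in a window of side $\eps^{-1/3}$ hardly distinguish $p_c+\eps$ from $p_c$, and the lower bound on $T$ follows.

For the upper bound we show that increasing $p$ by $\eps$ lowers the end of the highest barrier of length $n$ by order $\eps n$, in the sense of exponential moments. This exceeds the natural width of a barrier once $n$ is a large power of $1/\eps$. So at density $p_c+\eps$ a hole of size $\eps^{-C}$ is likely to keep growing, and such a hole occurs within distance $\exp(\eps^{-C'})$ of the origin.

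\section{Additional notation and definitions}\label{sec:notation}

\subsection{Notation}

Throughout, $c$ and $C$ denote positive absolute constants whose values may change from line to line. We use the Harris and van den Berg--Kesten inequalities and Russo's formula as stated in \cite[Chapter 2]{Gri}.

We change coordinates so that the set of sites is $\TT=\{(x,y)\in\ZZ^2:x+y\text{ is even}\}$ and the three vectors in \eqref{eq:nbrs} are
\[
a_0=(0,-2),\qquad a_1=(1,1),\qquad a_2=(-1,1).
\]
We refer to $x$ as the \emph{column} and to $y$ as the \emph{height}. Two sites are \emph{adjacent} if they differ by some $\pm a_i$. The map $(x,y)\mapsto(\sqrt3x/2,y/2)$ draws $\TT$ as the triangular lattice with unit edges. The model is invariant under translations, under the reflection $x\mapsto-x$, and under rotation through $2\pi/3$.

The linear forms
\[
y_0=y,\qquad y_1=-(3x+y)/2,\qquad y_2=(3x-y)/2
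\]
sum to zero and are permuted by the rotation. They satisfy $y_i(a_i)=-2$, and $y_i(a_j)=1$ for $j\neq i$. We measure distances in the norm $\|v\|=\max_i|y_i(v)|$, and put $\Lambda_r=\{v\in\TT:\|v\|\leq r\}$. Note that $\|a_i\|=2$, that $\|a_i-a_j\|=3$ for $j\neq i$, and that $|y|\leq\|v\|$ and $|x|\leq2\|v\|/3$.

A set $F$ is \emph{closed} if $[F]=F$. Each half-plane $\{y_i\leq b\}$ is closed, and so is any intersection of closed sets. The \emph{size} of a finite non-empty set $B$ is $s(B)=\sum_i\max_By_i$. We have $s([B])=s(B)$, and
\begin{equation}\label{eq:size}
\diam B\leq s(B)\leq3\diam B,\qquad s(B\cup B')\leq s(B)+s(B')+3\dist(B,B').
\end{equation}

\subsection{Holes and clusters}

The \emph{holes} of a set $B$ are the connected components of $[B]$. For $h\geq10$, an \emph{$h$-cluster} is a finite set $B$ such that $[B]$ is connected and $h\leq s(B)\leq3h$.

\begin{lemma}\label{lem:AL}
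Let $H$ be a hole of a finite set $B$. Then $H=[B\cap H]$. If $s(H)\geq h\geq10$, then $B\cap H$ contains an $h$-cluster.
\end{lemma}

\begin{proof}
Partition $B$ into singletons. Repeatedly unite two parts whose closures meet, or are adjacent, or contain $v+a_i$ and $v+a_j$ respectively for some site $v$ and some $i\neq j$. Every part has connected closure, because a newly infected site is adjacent to the sites that infect it. When the process stops, the closures of the parts are the holes of $B$. By \eqref{eq:size}, the first part inside $H$ to have size at least $h$ has size at most $2h+9$.
\end{proof}

Define
\[
\lambda_p(h)=\PP_p(A\text{ contains an $h$-cluster that meets }\Lambda_h).
\]
The event is increasing and depends only on $A\cap\Lambda_{4h}$. For $r\geq h$ we have
\begin{equation}\label{eq:union}
\PP_p(A\cap\Lambda_r\text{ contains an $h$-cluster})\leq C(r/h)^2\lambda_p(h).
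\end{equation}
Comparing the weights of individual configurations gives
\begin{equation}\label{eq:ratio}
\lambda_{p'}(h)\leq(p'/p)^{Ch^2}\lambda_p(h)\qquad\text{for }p\leq p'.
\end{equation}

Suppose that the origin is in a hole of $A$ of diameter at least $n$. Then it is in a hole of some finite $B\subset A$ whose size lies in $[2^k,2^{k+1})$, where $2^k>n/2$. By Lemma~\ref{lem:AL}, $A\cap\Lambda_{2^{k+1}}$ contains a $2^k$-cluster. Hence, for $n\geq20$,
\begin{equation}\label{eq:tail}
\PP_p(\text{the origin is in a hole of diameter at least }n)\leq C\sum_{2^k>n/2}\lambda_p(2^k).
\end{equation}

\subsection{Barriers}

A \emph{path} over an interval $I$ of integers is a set of sites $\{(x,\gamma(x)):x\in I\}$ with $|\gamma(x+1)-\gamma(x)|=1$. Its \emph{length} is $|I|-1$. The quantity $y-\gamma(x)$ is even, and changes by at most $2$ between adjacent sites. So a connected set that lies in the columns of $I$, and has sites both above and below the path, must meet the path.

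Say that a site $v$ is \emph{clear of} $F$ if none of $v$, $v+a_1$ and $v+a_2$ is in $F$.

\begin{lemma}\label{lem:shield}
Let $F$ be closed, let $\gamma$ be a path over $\ZZ$ all of whose sites are clear of $F$, and let $Z=\{(x,y):y<\gamma(x)\}$. Then $F\cup Z$ is closed.
\end{lemma}

\begin{proof}
Let $v\notin F\cup Z$. If $v$ is on the path, then neither $v+a_1$ nor $v+a_2$ is in $F\cup Z$. If $v$ is above the path, then none of the sites $v+a_i$ is in $Z$, and at most one is in $F$.
\end{proof}

For $h\geq10$, define the \emph{local closure}
\[
L_h(A)=\{v:v\in[A\cap(v+\Lambda_h)]\}.
\]
By Lemma~\ref{lem:AL}, it contains every hole of size at most $h$ of every finite subset of $A$. Let $G_h$ be the set of sites that are clear of $L_h(A)$. This set decreases when $A$ or $h$ increases. An \emph{$h$-barrier} is a path contained in $G_h$. Rotating these definitions gives barriers in two further \emph{orientations}, which we use only where we say so.

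\begin{lemma}\label{lem:grow}
Let $r_0\geq10$ and $r_1\geq h+2$. Suppose that $\Lambda_{r_0}\subset A$ and that, for each integer $r\in(r_0,r_1]$, the set $\Lambda_{2r}$ contains no $h$-barrier of length $r-1$ in any orientation. Then $\Lambda_{r_1}\subset[A\cap\Lambda_{3r_1}]$.
\end{lemma}

\begin{proof}
Let $F=[A\cap\Lambda_{3r_1}]$, and suppose that a site $z\notin F$ of least norm $r$ has $r\leq r_1$. Then $r>r_0$. After a rotation, $y_0(z)$ is the largest of the $y_i(z)$. This forces $0\leq y(z)\leq r$ and $|x(z)|\leq r/2$.

For $|x|\leq r/2$, let $\gamma(x)\in[0,\infty]$ be the least non-negative height of a site in column $x$ that is not in $F$. The site of height $0$ or $1$ in this column has norm less than $r$, so $\gamma(x)\geq2$. If $\gamma(x)$ is finite and $v=(x,\gamma(x))$, then $v\notin F$ and $v+a_0\in F$. Since $F$ is closed, $v$ is clear of $F$, and so $\gamma(x\pm1)\leq\gamma(x)+1$ within the range of definition.

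As $\gamma(x(z))\leq r$, it follows that $\gamma$ is a path in $\Lambda_{2r}$ of length at least $r-1$. Finally, $L_h(A)\cap\Lambda_{2r+2}\subset F$, so this path is an $h$-barrier, a contradiction.
\end{proof}

\section{Barriers in a finitely dependent environment}\label{sec:oriented}

In this section $G$ is any random subset of $\TT$ with the following properties.
\begin{itemize}
\item Its law is invariant under translations and under $x\mapsto-x$.
\item For some even integer $\ell$, called the \emph{range}, the restrictions of $G$ to two sets are independent whenever each point of the first differs from each point of the second by at least $\ell$ in column or in height.
\end{itemize}
The set $G_h$ has these properties with $\ell=2\lceil h\rceil+6\leq3h$. A \emph{barrier} is now a path in $G$.

Let $\pi(r)$ be the probability that a barrier of length $r$ starts at the origin. We call $G$ \emph{viable} if $\pi(r)$ does not decay exponentially in $r$.

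Consider the barriers that start in column $0$ at height at most $0$. For even $n$, let $R(n)$ be the greatest height at which one of them reaches column $n$, with $R(n)=-\infty$ if none does. Let $M^+(n)$ be the greatest height that one of them attains in the columns $[0,n]$, or $0$ if this is larger. Define $M^-(n)\geq0$ in the same way with the sign of $y$ reversed. Thus $R(n)\leq M^+(n)\leq n$.

\begin{lemma}\label{lem:sub}
Let $n\geq\ell$ be even, let $t>0$, and put $q(n,t)=e^{t\ell}\,\EE e^{tR(n)}$. For every integer $k\geq1$,
\[
\pi\big(k(n+\ell)\big)\leq2q(n,t)^k\qquad\text{and}\qquad\EE e^{tM^\pm(kn)}\leq\big(e^{t\ell}\,\EE e^{tM^\pm(n)}\big)^k .
\]
Moreover, $G$ is viable if and only if $q(n,t)\geq1$ for all such $n$ and $t$.
\end{lemma}

\begin{proof}
Consider blocks of columns of length $n$, separated by gaps of length $\ell$. Let $S_0=0$. Let $S_{j+1}$ be $\ell$ plus the greatest final height of a barrier that crosses the $j$th block starting at height at most $S_j$. Given the earlier blocks, $S_{j+1}-S_j$ is distributed as $R(n)+\ell$. Also $R(k(n+\ell))\leq S_k$, so $\PP(R(k(n+\ell))\geq0)\leq q(n,t)^k$. A barrier from the origin ends at height at least $0$ or at most $0$, and reflection turns one of the second kind into a barrier from height at most $0$ to height $0$. This proves the first inequality. The second is proved in the same way, with blocks of length $n-\ell$.

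The first inequality shows that $G$ is not viable if some $q(n,t)<1$. Conversely, if $\pi(n)\leq e^{-2tn}$ for all large $n$, then $\PP(R(n)\geq-n)\leq(n+1)e^{-2tn}$. Hence $\EE e^{tR(n)}\leq(n+2)e^{-tn}$, and $q(n,t)\to0$.
\end{proof}

We need one standard fact, which follows from the domination theorem of \cite{LSS} and the contour argument in \cite[\S10]{Dur}. Suppose that the vertices of $\{(i,j):i+j\text{ even}\}$ are declared good with a fixed finite range of dependence, and that each is good with probability sufficiently close to $1$. Then, for every $m\geq2$, with probability at least $1/2$ there is a sequence of good vertices $(i,j_i)$, $0\leq i\leq m$, with $|j_{i+1}-j_i|=1$ and $|j_i|\leq C\log m$.

Let $K=\kappa^2$, where $\kappa$ is a sufficiently large even absolute constant. For $k\geq0$ put
\[
n_k=K^{k+1}\ell,\qquad W_k=(K-1)^kK\ell .
\]
Thus $W_k=n_0^{c_0}n_k^{1-c_0}$, where $c_0=1-\log(K-1)/\log K$ is small and positive. Say that level $k$ is \emph{narrow} if
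\[
\EE e^{M^+(n_k)/W_k}\leq e\qquad\text{and}\qquad\EE e^{M^-(n_k)/W_k}\leq e .
\]
Level $0$ is always narrow.

\begin{lemma}\label{lem:thin}
\textup{(i)} If some level is not narrow, then $G$ is viable.

\textup{(ii)} If $G$ is viable and $N\geq\ell$, then with probability at least $1/20$ there is a barrier over $[0,N]$ contained in $\{|y|\leq C\ell^{c_0}N^{1-c_0}\}$.
\end{lemma}

\begin{proof}
\emph{A narrow level.} Suppose that $G$ is viable and that level $k$ is narrow, and write $W=W_k$ and $R=R(n_k)$. By Lemma~\ref{lem:sub} and the Cauchy--Schwarz inequality,
\[
0.9\leq\EE e^{R/2W}\leq e^{-1}+\big(e\,\PP(R\geq-2W)\big)^{1/2},
\]
so $\PP(R\geq-2W)\geq1/10$. By Markov's inequality, $\PP(M^+(n_k)\geq5W)\leq e^{-4}$. By reflection, $e^{-4}$ also bounds the probability that a barrier over $[0,n_k]$ ending at height at least $-2W$ visits height $-7W$. So with probability at least $1/20$ there is a barrier over $[0,n_k]$ in $\{|y|\leq7W_k\}$.

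\emph{The first level that is not narrow.} Suppose that level $k-1$ is narrow and level $k$ is not, and now write $n=n_{k-1}$ and $W=W_{k-1}$. We do not assume viability here, so we may reverse the sign of $y$ and suppose that the condition fails for $M=M^+(Kn)$. Since $K\ell\leq W$, Lemma~\ref{lem:sub} with $t=1/W$ gives
\begin{equation}\label{eq:dev}
\PP\big(M^\pm(jn)\geq(j+1+u)W\big)\leq e^{-u}\qquad(0\leq j\leq K,\ u\geq0).
\end{equation}
Let $\zeta=M/((K-1)W)-1$, so that $\EE e^\zeta>1$. By \eqref{eq:dev}, $\PP(\zeta\geq(2+u)/(K-1))\leq e^{-u}$, and hence $\EE(e^\zeta-1)^+\leq C/K$. It follows that $\EE(1-e^\zeta)^+\leq C/K$, and therefore
\[
\PP\big(M<(K-\kappa)W\big)\leq C/\kappa ,
\]
with $C$ independent of $\kappa$.

We next show that a barrier which rises this far is nearly straight. For each $0\leq j\leq K$, each of the following events has probability at most $e^{-\kappa}$, by \eqref{eq:dev} and the symmetries of $G$.
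\begin{itemize}
\item A barrier starting in column $0$ at height at most $0$ reaches height $(j+1+\kappa)W$ by column $jn$.
\item A barrier starting in column $jn$ at height at most $(j-1-2\kappa)W$ reaches height $(K-\kappa)W$ by column $Kn$.
\item A barrier ending in column $jn$ at height at least $(j-1-2\kappa)W$ has height at most $(j-3-3\kappa)W$ in one of the previous $n$ columns.
\end{itemize}
Suppose that none of them occurs and that $M\geq(K-\kappa)W$. Then the barrier attaining $M$ extends beyond column $(K-1-2\kappa)n$, and until then it stays within $(3\kappa+3)W$ of the line $y=Wx/n$. So, with probability at least $1-C/\kappa$, there is a barrier over $[0,3Kn/4]$ within vertical distance $4\kappa W$ of this line. By reflection, the same holds for the line of slope $-W/n$.

Let $L=Kn/2$ and $H=KW/4$. For $i+j$ even, call $(i,j)$ \emph{good} if each of the two lines of slope $\pm W/n$ through $(iL,jH)$ is followed, to within $4\kappa W$, by a barrier over $[iL-L/2,iL+L]$. These events have probability at least $1-C/\kappa$, and their range of dependence does not depend on $\kappa$.

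The rising and falling barriers of a good vertex $(i,j)$ meet within $5\kappa n$ of column $iL$. If $(i+1,j+1)$ is also good, then its falling barrier meets the rising barrier of $(i,j)$ within $5\kappa n$ of column $iL+3L/4$. The same holds for $(i+1,j-1)$ with rising and falling exchanged. As $5\kappa n<L/8$, these meetings occur in the right order for a directed sequence of good vertices to yield a barrier. By the fact quoted above, for every $N\geq n_k$, with probability at least $1/2$ there is a barrier over $[0,N]$ in
\begin{equation}\label{eq:log}
\{|y|\leq CW_k\log(2N/n_k)\}.
\end{equation}
In particular $\pi(N)$ does not decay exponentially, which proves (i).

For (ii), take the least $k$ with $n_k\geq N$. If level $k$ is narrow, use the first part of the proof. Otherwise apply \eqref{eq:log}, with length $n_k$, at the first level $k'\leq k$ that is not narrow. Since $W_{k'}\log(2n_k/n_{k'})\leq CW_k$, in both cases the barrier lies in $\{|y|\leq CW_k\}$.
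\end{proof}

\section{Holes at criticality: The proof of Theorem~\ref{thm:tail}}\label{sec:critical}

We write $R_h$ for the variable $R$ associated with $G_h$. If $G_h$ is viable at $p$, then it remains so when $h$ or $p$ is decreased.

\begin{lemma}\label{lem:viable}
At $p=p_c$, the set $G_h$ is viable for every $h\geq10$.
\end{lemma}

\begin{proof}
Otherwise some $q(n,t)<1$. Each event $\{R_h(n)\geq a\}$ depends on finitely many sites and $R_h(n)\leq n$, so $q(n,t)$ is continuous in $p$. Hence $G_h$ fails to be viable at some $p<p_c$. At this $p$, if $r_0$ is large then with probability at least $1/2$ the condition on barriers in Lemma~\ref{lem:grow} holds for all $r>r_0$. This event is increasing, as is $\{\Lambda_{r_0}\subset A\}$. By Harris's inequality and Lemma~\ref{lem:grow}, $\PP_p([A]=\TT)>0$. By ergodicity $\theta(p)=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:small}
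We have $\lambda_{p_c}(h)\to0$ as $h\to\infty$.
\end{lemma}

\begin{proof}
We work at $p_c$. Let $\alpha_h$ be the infimum of those $a$ for which $\PP(R_h(N)\geq aN)$ decays exponentially in $N$. Clearly $\alpha_h\leq1$. Also $\alpha_h\geq0$, since otherwise $\EE e^{tR_h(N)}\to0$ for small $t$, contrary to Lemmas~\ref{lem:sub} and~\ref{lem:viable}. Let $\alpha=\inf_h\alpha_h$.

Fix $\delta>0$. Choose $m$ with $(1-\delta/1000)^m\leq1/8$, put $\eta=1/(4000m)$, and choose $h_0$ with $\alpha_{h_0}<\alpha+\eta$. Let $\ell_0$ be the range of $G_{h_0}$. Suppose that $\lambda_{p_c}(h)\geq\delta$ for some sufficiently large $h$. We shall show that $\alpha_{3h}\leq\alpha-\eta$, which is absurd.

\emph{Clusters obstruct straight paths.} Let $f=y-\alpha x$. In the Euclidean picture $f$ has gradient of length at least $2$, and a set of size at least $h$ has diameter at least $h/6$. So one of the three rotations of $f$ varies by at least $h/4$ on such a set. Hence, with probability at least $\delta/3$, there is an $h$-cluster in $A$ whose closure lies in $\Lambda_{4h}$ and on which $f$ varies by at least $h/4$.

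Since $|f|\leq8h$ on $\Lambda_{4h}$, there is a multiple $b$ of $h/20$ such that, with probability at least $\delta/1000$, such a closure has sites with $f\leq b-h/10$ and sites with $f\geq b+h/10$. By translation we obtain the following. For each even $x_0$, there is an event of probability at least $\delta/1000$, determined by the columns within $4h$ of $x_0$, on which $L_{3h}(A)$ meets every path that crosses those columns inside the strip $\{|f|\leq h/20\}$.

\emph{Steep barriers are straight.} Let $N\in[30mh,31mh]$ be even. Consider the $h_0$-barriers over $[0,N-\ell_0]$ that start at height at most $0$ and lie in $G_{3h}$ in the columns $[N/4,3N/4]$. Let $\tilde R$ be the greatest final height of such a barrier, or $-N$ if this is larger.

By the choice of $h_0$ and a union bound, with probability $1-o(1)$ as $h\to\infty$, every $h_0$-barrier in $[0,N]\times[-3N,3N]$ satisfies
\[
\gamma(x')-\gamma(x)\leq(\alpha+\eta)(x'-x)+\eta N\qquad\text{for all }x<x'.
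\]
On this event $\tilde R\leq(\alpha+2\eta)N$. Moreover, any barrier witnessing $\tilde R\geq(\alpha-3\eta)N$ then satisfies $|\gamma(x)-\alpha x|\leq5\eta N\leq h/20$ throughout. There is room for $m$ independent obstructions in the columns $[N/4,3N/4]$, so
\[
\PP\big(\tilde R\geq(\alpha-3\eta)N\big)\leq1/8+o(1).
\]
Consequently $\EE\tilde R+\ell_0\leq(\alpha-2\eta)N$ when $h$ is large.

The versions of $\tilde R$ for consecutive blocks of $N$ columns depend on disjoint sets of sites. As in Lemma~\ref{lem:sub}, $R_{3h}(kN)$ is therefore dominated by a sum of $k$ independent copies of the bounded variable $\tilde R+\ell_0$. Hoeffding's inequality now gives $\alpha_{3h}\leq\alpha-\eta$.
\end{proof}

The next lemma is the renormalization step. Its proof covers the clusters with triangles whose sides are barriers.

\begin{lemma}\label{lem:renorm}
There are absolute constants $\beta>0$ and $u_0$ with the following property. If $G_h$ is viable at $p$, if $u\geq u_0$, and if $\lambda_p(h)\leq u^{-3}$, then $\lambda_p(uh)\leq\exp(-u^\beta)$.
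\end{lemma}

\begin{proof}
Let $n=uh$ and $B=A\cap\Lambda_{4n}$, so that $[B]\subset\Lambda_{8n}$. Put $w=\lceil nu^{-c_0/2}\rceil\geq h$. A \emph{layer} is a set $\{jw\leq y_i<(j+1)w\}$, where $j\in\ZZ$ and $i\in\{0,1,2\}$.

Each layer contains at least $cu^{c_0/2}$ strips of height $Cnu^{-c_0}$ at mutual distance at least $3h$. Apply Lemma~\ref{lem:thin}(ii) in each strip. With probability at least $1-Cu\exp(-cu^{c_0/2})$, every layer that meets $\Lambda_{9n}$ contains an $h$-barrier, in the corresponding orientation, crossing all the columns that meet $\Lambda_{9n}$. Suppose that this is so.

Take a maximal collection $B_1,\dots,B_m$ of disjoint $h$-clusters in $B$, and let $F$ be the closure of the rest of $B$. By Lemma~\ref{lem:AL} every component of $F$ has size less than $h$, so $F\subset L_h(A)\cap\Lambda_{8n}$. Extending the barriers by zigzags, and using zigzags in the remaining layers, we obtain in every layer a doubly infinite path that is clear of $F$.

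For a finite non-empty set $D$ and each $i$, consider the lowest layer in orientation $i$ that lies wholly above $D$. Let $Z(D)$ be the set of sites lying strictly below the paths in all three of these layers. Then $D\subset Z(D)$ and $s(Z(D))\leq s(D)+6w$. By Lemma~\ref{lem:shield}, $F\cup Z(D)$ is an intersection of three closed sets, and so is closed.

Starting from $B_1,\dots,B_m$, repeatedly replace two sets $D$ and $D'$ by their union whenever $\dist(Z(D),Z(D'))\leq h+4$. By \eqref{eq:size}, each step increases the sum of the sizes by at most $18w$. We end with sets $D_j$ of size at most $21wm$ such that the $Z(D_j)$ are more than $h+4$ apart. The set $F\cup\bigcup_jZ(D_j)$ is then closed, so it contains $[B]$. A connected subset of it either lies in a component of $F$, or lies within distance $h+2$ of a single $Z(D_j)$. Thus every hole of $B$ has size at most $21w(m+1)$.

So if $B$ contains an $n$-cluster, then $m\geq u^{c_0/2}/50$. By \eqref{eq:union} and the van den Berg--Kesten inequality,
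\[
\lambda_p(n)\leq Cu\exp(-cu^{c_0/2})+(C/u)^{u^{c_0/2}/50}.
\]
This proves the lemma with $\beta=c_0/3$.
\end{proof}

We record the outcome in a form that is also valid slightly above $p_c$.

\begin{lemma}\label{lem:uniform}
There are absolute constants $\nu>0$, $p_1\in(p_c,1/2]$ and $d_0$ with the following property. If $p\leq p_1$, $h\geq d_0$, and $G_h$ is viable at $p$, then
\[
\lambda_p(n)\leq\exp(-n^\nu)\qquad\text{for all }d_0\leq n\leq3h.
\]
\end{lemma}

\begin{proof}
Increase $u_0$ so that $\exp(-u^{\beta/2})\leq u^{-3}$ for $u\geq u_0$. By Lemma~\ref{lem:small} and continuity, there are $h_1\geq10$ and $p_1\in(p_c,1/2]$ such that $\lambda_p(h_1)\leq u_0^{-6}$ for all $p\leq p_1$. We claim that
\[
\lambda_p(uh_1)\leq\exp(-u^{\beta/2})\qquad\text{whenever }u\geq u_0\text{ and }\sqrt u\,h_1\leq h.
\]
For $u\leq u_0^2$, apply Lemma~\ref{lem:renorm} at scale $h_1$. For larger $u$, apply it at scale $\sqrt u\,h_1$ with ratio $\sqrt u$; its hypothesis holds by the claim for $\sqrt u$. The lemma follows with $\nu=\beta/3$ and $d_0$ large.
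\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
By Lemmas~\ref{lem:viable} and~\ref{lem:uniform},
\begin{equation}\label{eq:critical}
\lambda_{p_c}(n)\leq\exp(-n^\nu)\qquad\text{for all }n\geq d_0.
\end{equation}
Now apply \eqref{eq:tail}.
\end{proof}

\section{The response of barriers to a change of density}\label{sec:response}

From now on we take $d_0$ to be a sufficiently large power of two.

\begin{lemma}\label{lem:response}
Let $p\in[p_c,1/2]$ and $h\geq d_0$, and suppose that $\lambda_p(d)\leq2\exp(-d^\nu)$ for $d_0\leq d\leq3h$. Then, for all even $N$ and all $t\in(0,1]$,
\[
-\frac{d}{dp}\log\EE_pe^{tR_h(N)}\geq ctN .
\]
\end{lemma}

\begin{proof}
Write $R=R_h(N)$ and $\omega=1-e^{-2t}$. All heights $a$, $b$ and $z$ in this proof are even. We have $\EE e^{tR}=\omega\sum_ae^{ta}\PP(R\geq a)$. The event $\{R\geq a\}$ is decreasing, is empty for $a>N$, and depends on polynomially many sites in $N+|a|$. So Russo's formula gives
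\begin{equation}\label{eq:russo}
-\frac{d}{dp}\EE e^{tR}=\omega\sum_ae^{ta}\sum_v\PP(v\text{ is pivotal for }R\geq a).
\end{equation}
We shall find many pivotal sites near each even column $x\in[0,N]$. Fix $x$, and translate so that the barriers run from column $-x$ to column $N-x$.

\emph{Cutting the environment in two.} Let $A^-$ be the part of $A$ in the columns up to and including $0$, and let $A^+=A\setminus A^-$. A \emph{left barrier} is a path over $[-x,0]$ that is clear of $L_h(A^-)$. A \emph{right barrier} is a path over $[0,N-x]$ that is clear of $L_h(A^+)$. Every $h$-barrier over $[-x,N-x]$ consists of one of each.

Let $U(z)$ be the least initial height of a left barrier that ends at height at least $z$. Let $V(z)$ be the greatest final height of a right barrier that starts at height at most $z$. Put $\phi(z)=e^{-tU(z)}$ and $\psi(z)=e^{tV(z)}$. These two families are independent, they are decreasing functions of $A$, and
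\[
\EE\phi(z)=e^{-tz}\,\EE\phi(0),\qquad\EE\psi(z)=e^{tz}\,\EE\psi(0).
\]
Let $Y$ be the greatest final height of a left barrier starting at height at most $0$. By translation invariance, $Y$ has the law of $-U(0)$. Since $R\leq V(Y)$, we get $\EE e^{tR}\leq\EE\phi(0)\,\EE\psi(0)$. Therefore the non-negative variable
\[
J=\big(\phi(0)-\phi(2)\big)\big(\psi(0)-\psi(-2)\big)
\]
satisfies
\begin{equation}\label{eq:J}
\EE J=\omega^2\,\EE\phi(0)\,\EE\psi(0)\geq\omega^2\,\EE e^{tR}.
\end{equation}
Summing geometric series, we also have
\begin{equation}\label{eq:Jsum}
J=\omega^2\sum_{a,b}e^{t(a-b)}\mathbf 1_{E_{a,b}},\qquad E_{a,b}=\{U(0)\leq b<U(2),\ V(-2)<a\leq V(0)\}.
\end{equation}

\emph{Large clusters near the origin contribute little.} Call a power of two $d\in[d_0,3h]$ \emph{bad} if $A\cap\Lambda_{8d}$ contains a $d$-cluster. Suppose that $d_*\geq d_0$ is a power of two and that no $d\geq d_*$ is bad. Let $A'\subset A$ and $v\in L_h(A')$. We claim that the hole $H$ of $A'\cap(v+\Lambda_h)$ containing $v$ satisfies
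\begin{equation}\label{eq:local}
s(H)<\max\{d_*,\|v\|/3\}.
\end{equation}
Indeed, $s(H)\leq3h$. If \eqref{eq:local} failed, take the power of two $d$ with $d\leq s(H)<2d$. Then $d\geq d_*$ and $H\subset\Lambda_{8d}$, so $d$ would be bad by Lemma~\ref{lem:AL}.

Now suppose that $d$ is the largest bad scale. Let $\phi^\circ$ and $\psi^\circ$ be the versions of $\phi$ and $\psi$ computed from $A\setminus\Lambda_{8d}$. Every site on a path that runs rightwards from column $0$, starting at height at most $-30d$, has norm at least $18d$. By \eqref{eq:local} with $d_*=2d$, the holes that decide whether such a site is clear avoid $\Lambda_{8d}$. Hence $\psi(-30d)=\psi^\circ(-30d)$, and in the same way $\phi(30d)=\phi^\circ(30d)$. Thus, when $d$ is the largest bad scale,
\[
J\leq J_d:=\big(\phi(0)-\phi^\circ(30d)\big)^+\big(\psi(0)-\psi^\circ(-30d)\big)^+ .
\]
Given $A\setminus\Lambda_{8d}$, the variable $J_d$ is a decreasing function of $A\cap\Lambda_{8d}$. The event that $d$ is bad is increasing, and depends only on $A\cap\Lambda_{8d}$. Harris's inequality and \eqref{eq:union} therefore give
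\[
\EE[J;\,d\text{ is the largest bad scale}]\leq C\lambda_p(d)\,\EE J_d .
\]
Since $\phi^\circ\geq\phi$ and $\psi^\circ\geq\psi$, we have
\[
\EE J_d\leq(1-e^{-30dt})^2\,\EE\phi(0)\,\EE\psi(0)\leq(15d)^2\,\EE J.
\]
Sum over $d$. As $d_0$ is large, the event $\mathcal N$ that no scale is bad satisfies $\EE[J;\mathcal N]\geq\EE J/2$. By \eqref{eq:J} and \eqref{eq:Jsum},
\begin{equation}\label{eq:mass}
\sum_{a,b}e^{t(a-b)}\PP(E_{a,b}\cap\mathcal N)\geq\tfrac12\EE e^{tR}.
\end{equation}

\emph{Joining the two halves.} Let $Q=\Lambda_{8d_0}$. Let $X_{a,b}$ be the event that some $h$-barrier over $[-x,N-x]$ starts at height at most $b$ and ends at height at least $a$. We claim that, on $E_{a,b}\cap\mathcal N$, the event $X_{a,b}$ fails for $A\cup Q$ and holds for $A\setminus Q$.

On $E_{a,b}$, every barrier witnessing $X_{a,b}$ for $A$ passes through the origin. This gives the first assertion. Also on $E_{a,b}$, there is a left barrier from height at most $b$ to the origin, and a right barrier from the origin to height at least $a$. We show that their union is clear of $L_h(A\setminus Q)$.

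Suppose that it is not, at a site in column $\pm r$. Then there is $v\in L_h(A\setminus Q)$ with $\|v\|\leq2r+2$ and $\pm x(v)\geq r-1$ that witnesses this. Apply \eqref{eq:local} to its hole, with $d_*=d_0$. If $r\geq2d_0$, the hole does not reach column $0$. Then $v\in L_h(A^\pm)$, contrary to the definition of left and right barriers. If $r<2d_0$, the hole lies inside $Q$, and so contains no site of $A\setminus Q$. This is impossible too, and the claim is proved.

When the claim applies, some choice of the configuration in $Q$ makes a site of $Q$ pivotal. Since $|Q|$ is a constant and $p\in[p_c,1/2]$,
\[
\PP(E_{a,b}\cap\mathcal N)\leq C\sum_{v\in Q}\PP(v\text{ is pivotal for }X_{a,b}).
\]
Translation by $(x,-b)$ takes $X_{a,b}$ to $\{R\geq a-b\}$ in the original coordinates. Insert this into \eqref{eq:mass} and sum over even $x\in[0,N]$. Each site lies in a bounded number of the translates of $Q$, so the double sum in \eqref{eq:russo} is at least $cN\,\EE e^{tR}$. As $\omega\geq ct$, the lemma follows.
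\end{proof}

We can now compare the critical point of $G_h$ with $p_c$.

\begin{lemma}\label{lem:compare}
Let $h$ be sufficiently large. If $p\leq p_1$ and $G_h$ is viable at $p$, then $p\leq p_c+2h^{-\nu/4}$.
\end{lemma}

\begin{proof}
We first show that $G_{h^2}$ is viable at $p'=p-h^{-\nu/4}$. By Lemma~\ref{lem:viable} we may assume that $p'>p_c$. Define the levels of Section~\ref{sec:oriented} using the range of $G_{h^2}$, and take the least $k$ with $n_k/W_k\geq h^{\nu/2}$. Put $N=n_k$ and $t=1/W_k$. Then $h^{\nu/2}\leq tN\leq2h^{\nu/2}$ and $h^2+2\leq N\leq h^C$.

Viability gives $\log\EE_pe^{tR_h(N)}\geq-1$. By Lemma~\ref{lem:uniform}, we may apply Lemma~\ref{lem:response} throughout $[p',p]$. Hence
\[
\log\EE_{p'}e^{tR_h(N)}\geq ch^{\nu/4}-1 .
\]
A path over $[0,N]$ from height at most $0$ to height at least $-N$ lies in $\Lambda_{3N}$. If $A\cap\Lambda_{4N}$ contains no $h$-cluster, then $G_h$ and $G_{h^2}$ agree on $\Lambda_{3N}$, by Lemma~\ref{lem:AL}. Therefore
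\[
\EE_{p'}e^{tR_h(N)}\leq\EE_{p'}e^{tR_{h^2}(N)}+1+e^{tN}\,CN^2\exp(-h^\nu).
\]
The last term tends to zero as $h\to\infty$, so $\EE_{p'}e^{tR_{h^2}(N)}>e$. Level $k$ is thus not narrow for $G_{h^2}$, and Lemma~\ref{lem:thin}(i) shows that $G_{h^2}$ is viable at $p'$.

Iterating, we find that $G_{h'}$ is viable at $p-2h^{-\nu/4}$ for every $h'$. At this density all holes are almost surely finite, by Lemma~\ref{lem:uniform} and \eqref{eq:tail}. So it is at most $p_c$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $h$ be sufficiently large, and let $p\geq p_c+3h^{-\nu/4}$. Then, for every $r$, the probability that an $h$-barrier of length $r$ starts at a given site is at most $6\exp(-r/h^C)$.
\end{lemma}

\begin{proof}
Let $p_*$ be the supremum of those $p\leq p_1$ at which $G_h$ is viable. By Lemmas~\ref{lem:viable} and~\ref{lem:compare}, $p_c\leq p_*\leq p_c+2h^{-\nu/4}$. By continuity, the conclusion of Lemma~\ref{lem:uniform} holds at $p_*$. By \eqref{eq:ratio}, the hypothesis of Lemma~\ref{lem:response} then holds throughout $[p_*,p_*+2h^{-3}]$.

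At density $p_*+h^{-3}$ the set $G_h$ is not viable, so all of its levels are narrow by Lemma~\ref{lem:thin}(i). Take the least $k$ with $n_k/W_k\geq h^4$, and put $N=n_k\leq h^C$ and $t=1/W_k$. Then $\log\EE e^{tR_h(N)}\leq1$ at density $p_*+h^{-3}$. By Lemma~\ref{lem:response}, this quantity is at most $1-ch$ at density $p_*+2h^{-3}$. Hence $q(N,t)\leq1/e$ at this and all larger densities, and the result follows from Lemma~\ref{lem:sub}.
\end{proof}

\section{The infection time: The proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:tail}, all holes are almost surely finite at $p_c$. So $\theta(p_c)>0$, by translation invariance. Let $p=p_c+\eps$ with $\eps$ small.

\emph{The lower bound.} Put $n=\eps^{-1/3}$ and $t=\exp(n^\nu/3)$. By \eqref{eq:critical} and \eqref{eq:ratio}, $\lambda_p(n)\leq2\exp(-n^\nu)$. So by \eqref{eq:union}, with probability $1-o(1)$ the set $A\cap\Lambda_{2t}$ contains no $n$-cluster.

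If $T\leq t$, then the origin is in a hole of $A\cap\Lambda_{2t}$. In the absence of $n$-clusters this hole has size less than $n$, so $0\in L_n(A)$. The last event depends on at most $Cn^2$ sites, and hence
\[
\PP_p(T\leq t)\leq\PP_{p_c}\big(0\in L_n(A)\big)+Cn^2\eps+o(1)\leq1-\theta(p_c)+o(1).
\]
Conversely, $\PP_p(T>t')\leq\PP_{p_c}(T>t')$, which tends to $\theta(p_c)$ as $t'\to\infty$. This proves the first limit for any $0<c<\nu/3$.

\emph{The upper bound.} Put $h=(3/\eps)^{4/\nu}$. By Lemma~\ref{lem:decay} there is $\xi$, with $h\leq\xi\leq\eps^{-C}$, such that an $h$-barrier of length $r$ starts at a given site with probability at most $6e^{-r/\xi}$. Let $r_0=\xi^2$ and $r_1=\exp(r_0^3)$.

Call a site $z$ a \emph{nucleus} if $z+\Lambda_{r_0}\subset A$ and, for each integer $r\in(r_0,\sqrt{r_1}]$, the set $z+\Lambda_{2r}$ contains no $h$-barrier of length $r-1$ in any orientation. The second condition is increasing, and has probability at least $1/2$ by a union bound. By Harris's inequality, $z$ is a nucleus with probability at least $\exp(-Cr_0^2)$.

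This event depends only on the sites within distance $3\sqrt{r_1}$ of $z$, so $\Lambda_{r_1}$ contains at least $cr_1$ independent candidates. Hence, with probability $1-o(1)$, there is a nucleus $z\in\Lambda_{r_1}$. Also with probability $1-o(1)$, the set $\Lambda_{3r_1}$ contains no $h$-barrier of length at least $\sqrt{r_1}-1$ in any orientation. Lemma~\ref{lem:grow}, applied around $z$, then shows that $0\in[A\cap\Lambda_{4r_1}]$. This closure has at most $Cr_1^2$ sites, and at least one of them is infected at each step until it is complete. Therefore
\[
T\leq Cr_1^2\leq\exp(\eps^{-C}),
\]
which proves the second limit.
\end{proof}

\section{Open problems}\label{sec:open}

We have not shown that the two exponents in Theorem~\ref{thm:main} can be brought together, and the values that our proof gives are very far apart. If holes do not change the universality class of the barriers, then the true exponent should be expressible in terms of those of oriented percolation.

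\begin{question}
{\bf (The exponent.)} Is there a constant $\mu$ such that, on the event that $T$ is large, $\log T=\eps^{-\mu+o(1)}$ with high probability as $\eps\searrow0$?
\end{question}

Theorem~\ref{thm:tail} gives a stretched exponential bound on the diameter of a hole for all $p\leq p_c$. We expect the critical point to differ from the densities below it.

\begin{conjecture}
{\bf (Tails of holes.)} The diameter of the hole containing the origin has an exponential tail for every $p<p_c$, but not for $p=p_c$.
\end{conjecture}

Section~\ref{sec:oriented} applies to any finitely dependent environment with the stated symmetries. The rest of our proof uses two features of DTBP: every infection is caused from within its own connected component, and holes are bounded by directed paths. For a general family, infection can travel along sparse chains that never form a solid hole, and we do not know how to control these.

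\begin{question}
{\bf (Other families.)} Does Theorem~\ref{thm:main} hold for every subcritical family on $\ZZ^2$ that is not symmetric in the sense of \cite{BBPS}?
\end{question}

\begin{thebibliography}{99}

\bibitem{AG} M. Aizenman and G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. \textbf{63} (1991).

\bibitem{AL} M. Aizenman and J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.

\bibitem{BBMS} P. Balister, B. Bollob\'as, R. Morris and P. Smith, \emph{Subcritical monotone cellular automata}, Random Structures Algorithms \textbf{64} (2024).

\bibitem{BBPS} P. Balister, B. Bollob\'as, M. Przykucki and P. Smith, \emph{Subcritical $\UU$-bootstrap percolation models have non-trivial phase transitions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 7385--7411.

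\bibitem{BSU} B. Bollob\'as, P. Smith and A. Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015).

\bibitem{Cha} L. Chayes, \emph{On the absence of directed fractal percolation}, J. Phys. A \textbf{28} (1995).

\bibitem{CPP} L. Chayes, R. Pemantle and Y. Peres, \emph{No directed fractal percolation in zero area}, J. Stat. Phys. \textbf{88} (1997).

\bibitem{DTT} H. Duminil-Copin, V. Tassion and A. Teixeira, \emph{The box-crossing property for critical two-dimensional oriented percolation}, Probab. Theory Related Fields \textbf{171} (2018).

\bibitem{Dur} R. Durrett, \emph{Oriented percolation in two dimensions}, Ann. Probab. \textbf{12} (1984), 999--1040.

\bibitem{Gri} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.

\bibitem{Har21} I. Hartarsky, \emph{$\UU$-bootstrap percolation: critical probability, exponential decay and applications}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{57} (2021); arXiv:1806.11405.

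\bibitem{Har22} I. Hartarsky, \emph{Bootstrap percolation, probabilistic cellular automata and sharpness}, J. Stat. Phys. \textbf{187} (2022); arXiv:2112.01778.

\bibitem{HS} I. Hartarsky and R. Szab\'o, \emph{Subcritical bootstrap percolation via Toom contours}, Electron. Commun. Probab. \textbf{27} (2022).

\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, \emph{Domination by product measures}, Ann. Probab. \textbf{25} (1997), 71--95.

\bibitem{TB} C. Toninelli and G. Biroli, \emph{A new class of cellular automata with a discontinuous glass transition}, J. Stat. Phys. \textbf{130} (2008).

\bibitem{TBF} C. Toninelli, G. Biroli and D. S. Fisher, \emph{Jamming percolation and glass transitions in lattice models}, Phys. Rev. Lett. \textbf{96} (2006), 035702.

\end{thebibliography}

\end{document}
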